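\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\F{\mathbb F}\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cH{\mathcal H}
\def\cI{\mathcal I}\def\cJ{\mathcal J}\def\cN{\mathcal N}\def\cS{\mathcal S}
\def\ba{\mathbf a}\def\bb{\mathbf b}\def\bff{\mathbf f}\def\bm{\mathbf m}
\def\IKS{I_{\rm KS}}\def\HS{{\rm HS}}\def\SC{{\rm SC}}
\def\muN{\mu_{\tt w}^{(N)}}\def\Mmd{\mathcal M^1_{m,d}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Large deviations for spectral measures of sub-Gaussian Wigner matrices}
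\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H_N$ be a real or complex Wigner matrix whose entries have regular sub-Gaussian tails, and let $e$ be a coordinate vector, a flat vector, or a mixture of the two. We show that the spectral measure of $(H_N,e)$ satisfies a full large deviation principle with speed $N$. The rate function depends on the law of the entries and is given by a variational formula over block Jacobi matrices. For real matrices and a coordinate vector, the condition on the tails is also necessary. For arbitrary sub-Gaussian entries, we show that the Killip--Simon functional remains the exact rate below a positive level, as soon as $\|e\|_\infty=o(N^{-1/4})$. The exponent $1/4$ is optimal.
\end{abstract}

\section{Introduction}

This paper deals with rare events for spectral measures of random matrices with independent entries. We first recall the object and what is known about it.

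If $H$ is a bounded self-adjoint operator and $e$ is a unit vector, the spectral measure of $(H,e)$ is the probability measure with moments $\langle e,H^ke\rangle$. For an $N\times N$ matrix with eigenvalues $\lambda_j$ and orthonormal eigenvectors $u_j$, it is
\[\muN=\sum_{j=1}^N|\langle u_j,e\rangle|^2\delta_{\lambda_j}.\]
Gamboa and Rouault \cite{GR} proved that, in the Gaussian ensembles, $(\muN)$ satisfies a large deviation principle (LDP) with speed $N$. Their rate function, denoted here by $\IKS$, is the functional of the Killip--Simon sum rule \cite{KS}: a reversed Kullback information with respect to the semicircle distribution, plus a sum over the outliers. The theorem has been extended to general potentials \cite{GNR1,GNR3} (see also \cite{BSZ}), to matrix measures \cite{GNR2}, to spiked invariant ensembles \cite{NR} and to high temperature \cite{GN}. All these works rest on invariance or on an exact tridiagonal model. A non-Gaussian Wigner matrix has neither.

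For Wigner matrices, the closest results concern the largest eigenvalue. Guionnet and Husson \cite{GH} showed that its rate function is the Gaussian one when the entries are sharp sub-Gaussian. Augeri, Guionnet and Husson \cite{AGH} found non-universal rates for other sub-Gaussian laws. Cook, Ducatez and Guionnet \cite{CDG} obtained a full LDP under further assumptions on the log-Laplace transform, together with universality near the edge. These papers use spherical integrals, which detect the extreme eigenvalues, whereas $\muN$ also involves the eigenvectors of the whole bulk.

We prove three results.
\begin{itemize}
\item The sequence $(\muN)$ satisfies a full LDP for every Wigner matrix with regular sub-Gaussian tails, sharp or not (Theorem \ref{main}). The vector $e$ may have finitely many large coordinates and a flat part. In the real case with $e=e_1$, the assumption on the tails is necessary and sufficient (Corollary \ref{nsc}).
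\item For independent sub-Gaussian entries, with no regularity and no common law, $\IKS$ is the exact rate below a level $c_0>0$ when $\|e\|_\infty=o(N^{-1/4})$. At all levels it is the rate up to a constant factor (Theorem \ref{near}).
\item For flat vectors, the rate function equals $\IKS$ everywhere if and only if the entries are sharp sub-Gaussian (Theorem \ref{crit}).
\end{itemize}
In general our rate function is variational and not in closed form. The full LDP does not cover vectors with mass on coordinates of size strictly between $N^{-1/2}$ and $1$.

We add a small noise to the iteration $e,He,H^2e,\dots$ and apply Lindeberg's method to the density of the resulting trajectory. Dembo, Lubetzky and Zeitouni \cite{DLZ} made such a comparison for Langevin dynamics with independent rows. Here the matrix is symmetric, and the entries on which the trajectory localizes cannot be replaced. We treat these by a covering with convex sets, in the spirit of \cite{CD}. The role of single rows and of blocks of size $\sqrt N$ was discovered in \cite{AGH,CDG}, and a pigeonhole separation of scales is used in \cite{CDG}. The comparison with $\IKS$ comes from the matrix sum rule of Damanik, Killip and Simon \cite{DKS}.

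Section 2 sets up the models and Section 3 their block tridiagonal representations. The full LDP is stated and proved in Section 4. Section 5 compares the rates with $\IKS$.

\section{Notation and models}

Let $\F=\R$ and $\beta=1$, or $\F=\mathbb C$ and $\beta=2$, and put $\beta'=\beta/2$. We write $x\cdot y=\operatorname{Re}(x^*y)$. In the real case, Hermitian means symmetric and unitary means orthogonal. The operator norm is $\|\cdot\|$. A star on a function denotes its Legendre transform.

\subsection{The moment topology}

As in \cite{GR}, $\Mmd$ is the set of probability measures on $\R$ determined by their moments, with a distance $d$ for the convergence of all moments. For each $K$, the measures supported by $[-K,K]$ form a compact set. We write $\bm_k(\nu)$ for the vector of the first $k$ moments of $\nu$, and $\bm_k(H,e)=(\langle e,H^je\rangle)_{1\le j\le k}$. These vectors are compared in the maximum norm.

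Let $\SC$ be the semicircle distribution on $[-2,2]$, let $\mathcal K$ be the Kullback information, and set
\[g(x)=x-1-\log x,\qquad \mathcal F(E)=\int_2^{|E|}\sqrt{t^2-4}\,dt .\]
If the support of $\nu$ is bounded and its points $E$ outside $[-2,2]$ accumulate at most at $\pm2$, put
\[\IKS(\nu)=\beta'\Big[\mathcal K(\SC\,|\,\nu)+\sum_E\mathcal F(E)\Big].\]
Otherwise put $\IKS(\nu)=\infty$. This is a good rate function \cite{GR}. The factor $\beta'$ appears because all our speeds are $N$.

\subsection{Wigner ensembles}

Fix $\sigma^2\ge2$. A random Hermitian $N\times N$ matrix $H$ is \emph{admissible} if its entries on and above the diagonal are independent and
\[\E\exp(\theta\cdot\sqrt NH_{ij})\le\exp(\sigma^2|\theta|^2/2)\qquad(\theta\in\F).\]
Write $H_S$ for its $S\times S$ block. The usual net argument gives
\begin{equation}\label{norm}
\P(\|H_S\|>u)\le C^{|S|}e^{-cNu^2}.
\end{equation}
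Hence the spectral measures are exponentially tight, and a change of $e$ by $o(1)$ in norm does not affect their large deviation bounds.

A variable in $\F\simeq\R^\beta$ is \emph{standard} if it is centered with covariance $\beta^{-1}{\rm Id}$. A \emph{Gaussian matrix}, of any size, is a Hermitian matrix $G$ with density proportional to $\exp(-\beta'N\Tr G^2/2)$.

Let $X$ be standard, with $\bar X$ distributed as $X$, and let $X_\circ$ be real and centered. In the \emph{Wigner matrix} $H_N$, the variables $\sqrt NH_{ij}$ are independent copies of $X$ for $i<j$ and of $X_\circ$ for $i=j$. Put $\Lambda(\theta)=\log\E e^{\theta\cdot X}$ and $\Lambda_\circ(\theta)=\log\E e^{\theta X_\circ}$.

\begin{definition}
The entries have \emph{regular sub-Gaussian tails} if the limits
\[\psi(\theta)=\lim_{s\to\infty}s^{-2}\Lambda(s\theta),\qquad \psi_\circ(\theta)=\lim_{s\to\infty}s^{-2}\Lambda_\circ(s\theta)\]
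exist, are finite and are differentiable.
\end{definition}

These limits are homogeneous of degree two. Differentiability is thus automatic in the real case, and when the real and imaginary parts of $X$ are independent. By convexity the convergence is locally uniform. It follows that $H_N$ is admissible for some $\sigma$, and that for each $\gamma>0$
\begin{equation}\label{tail}
\Lambda(\theta)\le\psi(\theta)+\gamma|\theta|^2+C_\gamma .
\end{equation}
By the G\"artner--Ellis theorem, $X/s$ satisfies the LDP with speed $s^2$ and rate $\psi^*$. The same facts hold for $X_\circ$.

We need two more estimates. If $Y$ is a row of independent standard variables with sub-Gaussian constant $\sigma$, and $\Theta$ is Hermitian, then
\begin{equation}\label{HW}
\log\E\exp(Y\Theta Y^*-\Tr\Theta)\le C\|\Theta\|_\HS^2\quad\text{for }\|\Theta\|\le c,
\end{equation}
where $c,C$ depend only on $\sigma$. This is the exponential form of the Hanson--Wright inequality. Its proof by decoupling \cite{RV} applies equally to $\F$-valued variables. Next, a volume argument shows that the Hermitian $s\times s$ matrices of rank at most $r$ and norm at most $K$ have a $\gamma$-net, for the operator norm, of cardinality at most $(CK/\gamma)^{Crs}$, when $\gamma\le K$.

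\begin{lemma}\label{rank}
Let $Y$ be a random Hermitian $s\times s$ matrix with $\log\E e^{N\Tr\Theta Y}\le CN\|\Theta\|_\HS^2$ for $\|\Theta\|\le c$. Given $\gamma,K,R>0$, there are $r$ and $\varepsilon>0$ such that, for $s\le\varepsilon N$,
\[\P\big(\|Y\|\le K\text{ and $Y$ has at least $r$ eigenvalues of modulus}>\gamma\big)\le e^{-RN}.\]
\end{lemma}

\begin{proof}
On this event $\Tr\Theta Y\ge r\gamma$ for some $\Theta$ of rank $r$ and norm $1$. So $\Tr\Theta Y\ge r\gamma/2$ for some $\Theta$ in a $\gamma/(4K)$-net. For a fixed $\Theta$, Chernoff's bound gives probability at most $e^{-Nur\gamma/4}$, with $u=\min(c,\gamma/(4C))$. Choose $r$ large and then $\varepsilon$ small.
\end{proof}

\subsection{Vectors with a profile}

The unit vectors $e=e^{(N)}$ \emph{have a profile} if
\[e=\Big(\alpha_1,\dots,\alpha_{\ell_0},\frac{\alpha_0\xi_{\ell_0+1}}{\sqrt N},\dots,\frac{\alpha_0\xi_N}{\sqrt N}\Big).\]
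Here $\ell_0\ge0$, $\alpha=(\alpha_1,\dots,\alpha_{\ell_0})$ and $\alpha_0=(1-|\alpha|^2)^{1/2}$ are fixed. The deterministic numbers $\xi_i=\xi_i^{(N)}$ satisfy $\sum|\xi_i|^2=N$, and their empirical law converges to the law of a variable $\xi$ with $\E|\xi|^2=1$. In particular the $|\xi_i|^2$ are uniformly integrable. The vector $e_1$ corresponds to $\ell_0=1$, $\alpha_1=1$, $\xi_i\equiv1$. We call $e$ \emph{flat} if $\ell_0=0$.

\section{Block tridiagonal representations}

\subsection{Spectral map and sum rule}

A block Jacobi matrix $\cJ$ on $\ell^2(\mathbb N;\F^p)$ has Hermitian diagonal blocks $\bb_0,\bb_1,\dots$ and invertible subdiagonal blocks $\ba_0,\ba_1,\dots$. Set
\[\cI(\cJ)=\beta'\sum_{j\ge0}\Big[\tfrac12\Tr\bb_j^2+\Tr g(\ba_j^*\ba_j)\Big].\]
We call $\cJ$ \emph{free} if $\bb_j=0$ and $\ba_j=1$ for all $j$. We call it \emph{eventually free} if this holds for large $j$ and all the $\ba_j$ are positive definite.

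Let $T$ be a bounded self-adjoint operator and $\bff$ a cyclic orthonormal family of $p$ vectors. Let $h$ be the density, with respect to $\SC$, of the absolutely continuous part of their $p\times p$ spectral measure. If the essential spectrum of $T$ lies in $[-2,2]$, put
\[\cS(T,\bff)=\beta'\Big[-\int\log\det h\,d\SC+\sum_E\mathcal F(E)\Big],\]
where $E$ runs over the eigenvalues outside $[-2,2]$, with multiplicity. Otherwise put $\cS(T,\bff)=\infty$.

\begin{theorem}[Damanik--Killip--Simon {\cite[(10.4)]{DKS}}, see also \cite{GNR2}]\label{dks}
If $\cJ$ is a bounded block Jacobi matrix and $\bff$ is an orthonormal basis of its first block, then $\cS(\cJ,\bff)=\cI(\cJ)$.
\end{theorem}

Suppose $\cS(T,\bff)<\infty$. Then $\det h>0$ almost everywhere, so the Gram--Schmidt procedure applied to $\bff,T\bff,T^2\bff,\dots$ never degenerates. In the resulting basis $T$ is a block Jacobi matrix with triangular off-diagonal blocks, and the theorem reads
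\begin{equation}\label{band}
\cS(T,\bff)=\beta'\sum_{i\ge1}\Big[\tfrac12T_{ii}^2+\sum_{i<j<i+p}|T_{ij}|^2+g(T_{i,i+p}^2)\Big].
\end{equation}

\subsection{Bordered matrices}

Let $S$ be a finite set and $p=|S|+1$. A \emph{triple} $(A,\Gamma,\cJ)$ consists of a Hermitian matrix $A$ indexed by $S$, a nonnegative definite matrix $\Gamma$ indexed by $\{0\}\cup S$, and an eventually free $\cJ$ with blocks indexed by $\{0\}\cup S$. View the columns $v_0$ and $v_S=(v_i)_{i\in S}$ of $\Gamma^{1/2}$ as vectors of the first block. For $\alpha\in\F^S$ and $\alpha_0$ as above, put
\begin{equation}\label{T}
T=\begin{pmatrix}A&v_S^*\\ v_S&\cJ\end{pmatrix},\qquad \Phi(A,\Gamma,\cJ)=\bm_k(T,\alpha\oplus\alpha_0v_0).
\end{equation}
Only the blocks of index $j<k$ enter $\Phi$. We shall use three properties.
\begin{itemize}
\item[(P1)] $\Phi$ and $\cI$ are unchanged if we adjoin indices, that is, pass to $(A\oplus0,\Gamma\oplus1,\cJ\oplus{\rm free})$.
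\item[(P2)] They are unchanged if $A$, $\Gamma$ and all blocks are conjugated by a unitary map of $\F^S$ which fixes $\alpha$, extended by $1$ on the index $0$.
\item[(P3)] If $A,\Gamma,\bb_j,\ba_j^2$ have norms at most $K$ and each moves by at most $\gamma\le1$, then $\Phi$ moves by at most $C(K,k)\sqrt\gamma$. If only $A$ moves, the bound is $C(K,k)\gamma$. The constant does not depend on $S$.
\end{itemize}
The last property follows from $\|Y^{1/2}-Z^{1/2}\|\le\|Y-Z\|^{1/2}$.

\begin{lemma}\label{lanczos}
Fix $A$, a vector $v\in\F^n$ and an $n\times S$ matrix $B$, with $n\ge(k+1)p$. Write $(v,B)=F\Gamma^{1/2}$ with $F$ an isometry. If $G$ is a Gaussian $n\times n$ matrix, then
\[\bm_k\Big(\begin{pmatrix}A&B^*\\B&G\end{pmatrix},\alpha\oplus\alpha_0v\Big)=\Phi(A,\Gamma,\cJ_N),\]
where $\cJ_N$ is free from index $k$ on and has the following properties.
\begin{enumerate}
\item Its blocks of index $j<k$ are independent, of norm at most $\|G\|$, and their law does not depend on $(A,v,B)$. The block $\bb_j$ is a Gaussian matrix, and $N\ba_j^2$ is the Gram matrix of $p$ independent standard Gaussian vectors of dimension $n-(j+1)p$.
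\item They are unchanged when $G$ is conjugated by a unitary map fixing the columns of $F$. Moreover $\|G\|\le C\|\cJ_N\|+\|G'\|$, with $G'$ a Gaussian matrix independent of them.
\item If $p$ is fixed and $n/N\to1$, they satisfy the LDP with rate $\cI$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the block form of the reduction of \cite{DE}, used in \cite{GNR2}. Set $\bb_0=F^*GF$ and write the polar decomposition $(1-FF^*)GF=F_1\ba_0$. By invariance, $\bb_0$, $(1-FF^*)GF$ and the compression of $G$ to $F^\perp$ are independent and Gaussian. Repeat with this compression and $F_1$. The matrix $G'$ is the compression left after $k$ steps. Point 3 is Cram\'er's theorem.
\end{proof}

\subsection{The Gram matrix of the border}

Let $S=L\sqcup M$. Consider the row $Z=(\xi,Y)$, where $Y=(Y_i)_{i\in S}$ and all coordinates are independent. The variable $Y_i$ has the law of $X$ for $i\in L$ and is standard Gaussian for $i\in M$. For Hermitian $\Theta$ put
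\[\lambda(\Theta,x)=\log\E\big[e^{Z\Theta Z^*}\,\big|\,\xi=x\big],\qquad
\cH(\Gamma)=\sup_\Theta\big\{\Tr\Theta\Gamma-\E\lambda(\Theta,\xi)\big\}.\]
The function $\cH$ is convex, vanishes at the identity, and is infinite unless $\Gamma_{00}=1$. It is invariant under unitary maps of $\F^M$. By Jensen's inequality, it does not increase when indices are adjoined to $M$ as in (P1).

A \emph{kernel} is a continuous function $f(x,y)$, bounded above and away from $0$, with $\E f(x,Y)=1$ for all $x$. Put $\Gamma(f)=\E[f(Z)Z^*Z]$ and ${\rm Ent}(f)=\E[f(Z)\log f(Z)]$.

\begin{lemma}\label{gram}
Let $D_N\subset\{\ell_0+1,\dots,N\}$ with $|D_N|/N\to1$. Let $\Gamma_N=N^{-1}\sum_{a\in D_N}Z_a^*Z_a$, where $Z_a=(\xi_a,Y^a)$ and the $Y^a$ are independent copies of $Y$.
\begin{enumerate}
\item $(\Gamma_N)$ satisfies the large deviation upper bound on compact sets with rate $\cH$.
\item If the law of each $Y^a$ is multiplied by $f(\xi_a,\cdot)$, then $\Gamma_N\to\Gamma(f)$ and $N^{-1}\sum_a\log f(Z_a)\to{\rm Ent}(f)$ in probability.
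\item $\cH$ is the lower semicontinuous envelope of $\Gamma\mapsto\inf\{{\rm Ent}(f):\Gamma(f)=\Gamma\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. If $\E\lambda(\Theta,\xi)<\infty$, then $\lambda(\Theta,x_0)<\infty$ for some $x_0$. Changing $x$ changes the exponent by an affine function of $Y$. For $0<u<1$, the inequalities of H\"older and Jensen therefore give $|\lambda(u\Theta,x)|\le C(1+|x|^2)$. This function of $x$ is convex up to a quadratic term, hence continuous. So $N^{-1}\sum_a\lambda(u\Theta,\xi_a)\to\E\lambda(u\Theta,\xi)\le u\E\lambda(\Theta,\xi)$. Apply Chernoff's bound \cite[Theorem 4.5.3]{DZ} and let $u\to1$.

2. The means converge and the variances are $O(1/N)$.

3. The function in question is convex. By the Fenchel--Moreau theorem it suffices to check that
\[\sup_f\E\big[f(Z)(Z\Theta Z^*-\log f(Z))\big]=\E\lambda(\Theta,\xi).\]
The inequality $\le$ is Jensen's. For the converse, truncate $\varphi=Z\Theta Z^*$ to $\varphi_K\in[-K,K]$ and take $f=e^{\varphi_K}/\E[e^{\varphi_K}|\xi]$. Since $f\le1$ on $\{\varphi<-K\}$, the expectation on the left is at least $\E\log\E[e^{\varphi_K}|\xi]-\E(\varphi+K)_-$. Let $K\to\infty$ and use Fatou's lemma.
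\end{proof}

\section{Large deviations in the Wigner ensemble}

\subsection{Introduction}

At speed $N$, the law of the entries is felt in two places: in finitely many rows, and in a block of size of order $\sqrt N$. In the next definition, an index of $L$ stands for one row, and an index of $M$ stands for a group of $\sqrt N/t$ rows. The rest of the matrix behaves as a Gaussian matrix and is described by $\cJ$.

\begin{definition}
A \emph{configuration} $\omega$ consists of disjoint finite sets $L\supset\{1,\dots,\ell_0\}$ and $M$, a number $t>0$, and a triple $(A,\Gamma,\cJ)$ on $S=L\cup M$ such that $\Gamma$ is invertible, $\Gamma_{00}=1$ and $A_{ii}=0$ for $i\in M$. Its \emph{measure} $\nu_\omega$ is the spectral measure of $(T,\alpha\oplus\alpha_0v_0)$ in \eqref{T}, with $\alpha$ completed by zeros. Its \emph{cost} is
\[\cC(\omega)=\cA(A,t)+\cH(\Gamma)+\cI(\cJ),\]
where, with sums over unordered pairs of distinct indices,
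\[\cA(A,t)=\sum_{i\in L}\psi_\circ^*(A_{ii})+\sum_{\{i,j\}\not\subset M}\psi^*(A_{ij})+\frac1{t^2}\sum_{\{i,j\}\subset M}\Lambda^*(tA_{ij}).\]
\end{definition}

When $S$ is empty, $\cJ$ is an ordinary Jacobi matrix and $\cC(\omega)=\IKS(\nu_\omega)$.

\subsection{Main result}

\begin{theorem}\label{main}
Let $H_N$ be a real or complex Wigner matrix with regular sub-Gaussian tails, and let $e$ have a profile. Then $(\muN)$ satisfies the LDP in $\Mmd$ with speed $N$ and good rate function
\[I(\nu)=\lim_{\varepsilon\downarrow0}\ \inf\{\cC(\omega):d(\nu_\omega,\nu)<\varepsilon\}.\]
\end{theorem}

\begin{proof}
The sets $\{|\bm_k(\cdot)-\bm_k(\nu)|<\eta\}$ form a base of neighborhoods of $\nu$. The two propositions below thus give the weak LDP with the lower semicontinuous rate $I$. By exponential tightness, the full LDP holds and $I$ is good \cite[Lemma 1.2.18]{DZ}.
\end{proof}

\begin{proposition}\label{upper}
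Let $x\in\R^k$ and $\eta,R>0$. If $\cC(\omega)\ge R$ whenever $|\bm_k(\nu_\omega)-x|\le4\eta$, then
\[\limsup_N\frac1N\log\P\big(|\bm_k(H_N,e)-x|\le\eta\big)\le-R.\]
\end{proposition}

\begin{proposition}\label{lower}
For every configuration $\omega$, every $k$ and every $\eta>0$,
\[\liminf_N\frac1N\log\P\big(|\bm_k(H_N,e)-\bm_k(\nu_\omega)|\le3\eta\big)\ge-\cC(\omega).\]
\end{proposition}

Before proving them, we show that the assumption on the tails cannot be weakened.

\begin{corollary}\label{nsc}
Let $X$ be real and standard, let $X_\circ$ have the law of $\sqrt2X$, and take $e=e_1$. Then $(\muN)$ satisfies an LDP in $\Mmd$ with speed $N$ and a good rate function if and only if $\Lambda(\theta)/\theta^2$ has finite limits at $+\infty$ and $-\infty$.
\end{corollary}

\begin{proof}
Only necessity remains. By contraction, the first moment, which has the law of $\sqrt{2/N}X$, satisfies an LDP with a good rate function. So $\P(|X|\ge K\sqrt N)\le e^{-N}$ for some $K$ and all large $N$, and $X$ is sub-Gaussian. Varadhan's lemma \cite[Theorem 4.3.1]{DZ} now shows that $N^{-1}\Lambda(\pm\sqrt N)$ converges. Finally, $\Lambda$ is monotone on each half-line.
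\end{proof}

\subsection{Comparison with partly Gaussian matrices}

Fix $k$ and $\delta>0$. Let $\zeta_0,\dots,\zeta_{k-1}$ be independent vectors of $\F^N$, independent of $H$, with density proportional to $e^{-N|\zeta|^2}$. The \emph{trajectory} $w=(w_0,\dots,w_k)$ of $H$ is
\[w_0=e,\qquad w_{j+1}=Hw_j+\delta\zeta_j .\]
Put $\bm(w)=(e\cdot w_j)_{1\le j\le k}$. Given $\eta$ and $R$, we choose $K$ large and then $\delta$ small and $K_1$ large, so that for every admissible $H$
\begin{equation}\label{good}
\begin{gathered}
\P\big(\|H\|\le K,\ \max_j|\zeta_j|\le K\big)\ge1-e^{-RN},\\
\text{and on this event }|w|\le K_1,\quad|\bm(w)-\bm_k(H,e)|\le\eta.
\end{gathered}
\end{equation}
Form the $N\times k$ matrices $V=(w_0,\dots,w_{k-1})$ and $W=(w_1,\dots,w_k)$, with rows $V_i$ and $W_i$. The density of $(w_1,\dots,w_k)$ is
\begin{equation}\label{dens}
p_H(w)=c_{N,k,\delta}\,\E\exp\big(-N\delta^{-2}\|HV-W\|_\HS^2\big).
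\end{equation}
In this formula $V$ and $W$ are deterministic, so the entries to be replaced may depend on $w$.

Let $L\subset S\subset\{1,\dots,N\}$. The \emph{hybrid} $H^{L,S}$ is obtained from $H$ by two changes. The entries $(i,j)$ with $i,j\notin L$ and $\{i,j\}\not\subset S$ are replaced by those of an independent Gaussian matrix. The diagonal entries indexed by $S\setminus L$ are set to $0$. Define
\[\rho_i=N^{-1/2}+\Big(\sum_{j=0}^k|w_j(i)|^2\Big)^{1/2},\qquad
\Delta(w;L,S)=\sum_{i\notin L}\rho_i^4+\sum_{i\notin L,\,j\notin S}\rho_i^2\rho_j^2\min(1,\sqrt N\rho_i\rho_j).\]
Note that $\sum\rho_i^2\le2+2K_1^2$ when $|w|\le K_1$.

\begin{lemma}\label{comp}
Let $H$ be admissible, with $\sqrt NH_{ij}$ standard for $i\ne j$. There is $C_1=C_1(\sigma,k,\delta,K_1)$ such that, for $|w|\le K_1$ and all $L\subset S$,
\[|\log p_H(w)-\log p_{H^{L,S}}(w)|\le C_1N\Delta(w;L,S).\]
\end{lemma}

\begin{proof}
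We replace the entries one at a time. All intermediate matrices are admissible. For any admissible $H$, put $\Xi=HV-W$, and let $\langle\cdot\rangle$ be the expectation under the law of $H$ reweighted by the exponential in \eqref{dens}. The weight is at most $1$, and its mean is at least $e^{-CN}$ by Jensen's inequality. So \eqref{norm} gives $\langle(1+\|H\|)^3\rangle\le C$.

\emph{A moment bound.} Let $\Xi_i^0$ be the row $\Xi_i$ computed with one given entry of row $i$ of $H$ set to $0$. We claim that
\begin{equation}\label{third}
\langle|\Xi_i^0|^3\rangle\le C\rho_i^3.
\end{equation}
Condition on the minor $H'$ obtained by removing the index $i$, and let $x=(\sqrt NH_{il})_l$. As a function of $x$, the weight is proportional to $e^{-U(x)}$, where
\[U(x)=\delta^{-2}\Big(\Big|\sum_lx_lV_l-\sqrt NW_i\Big|^2+|V_i|^2\sum_{l\ne i}|x_l|^2\Big)-y\cdot x .\]
The vector $y$ comes from the cross terms in the rows $l\ne i$. It depends only on $H'$, and $|y|\le C\lambda$ with $\lambda=\sqrt N\rho_i(1+\|H'\|)\ge1$. Since $x$ is centered, $\E_xU\le C\lambda^2$, hence $\E_xe^{-U}\ge e^{-C\lambda^2}$. For a unit vector $a$ we also have
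\[\E_xe^{\pm\lambda a\cdot x-U}\le\E_xe^{(y\pm\lambda a)\cdot x}\le e^{C\lambda^2}.\]
The reweighted conditional probability of $\{|a\cdot x|>u\lambda\}$ is thus at most $2e^{(C-u)\lambda^2}$, and the conditional third moment of $|a\cdot x|$ is at most $C\lambda^3$. Each real coordinate of $\sqrt N(\Xi_i^0+W_i)$ is a linear form in $x$ of bounded norm. Averaging over $H'$ gives \eqref{third}.

\emph{One replacement.} Let $i\ne j$ and $x=\sqrt NH_{ij}$. Given the other entries, the weight is proportional to $e^{\theta\cdot x-\tau|x|^2}$, where
\[|\theta|\le C\sqrt N\big(|\Xi_i^0|\rho_j+|\Xi_j^0|\rho_i\big),\qquad \tau=\delta^{-2}(|V_i|^2+|V_j|^2)\le CN\rho_i^2\rho_j^2 .\]
Put $u=(|\theta|^2+\tau)^{1/2}$. By \eqref{third}, $\langle u^3\rangle\le C(\sqrt N\rho_i\rho_j)^3$. Let $\varphi$ and $\tilde\varphi$ be the values of $\log\E_xe^{\theta\cdot x-\tau|x|^2}$ for the old and the new law of $x$. Both lie between $-C\tau$ and $\sigma^2|\theta|^2/2$. When $u\le1$, both equal $|\theta|^2/(2\beta)-\tau+O(u^3)$. Hence $|\varphi-\tilde\varphi|\le C\min(u^2,u^3)$.

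The ratio of the new density to the old one is $\langle e^{\tilde\varphi-\varphi}\rangle$. By Jensen's inequality, its logarithm is at least
\[-C\langle\min(u^2,u^3)\rangle\ge-CN\rho_i^2\rho_j^2\min(1,\sqrt N\rho_i\rho_j).\]
Exchanging the two laws gives the opposite bound. For a diagonal entry we use only $|\varphi-\tilde\varphi|\le Cu^2$, which gives $CN\rho_i^4$. It remains to sum over the replaced entries.
\end{proof}

Suppose that a family $\mathcal P$ of pairs $(L,S)$ contains, for each $w$ with $|w|\le K_1$, a pair with $C_1\Delta(w;L,S)\le\gamma$. Integrating the densities and using \eqref{good} twice, we get
\begin{equation}\label{transfer}
\P\big(|\bm_k(H,e)-x|\le\eta\big)\le e^{-RN}+e^{\gamma N}\sum_{(L,S)\in\mathcal P}\big(e^{-RN}+\P(\mathcal E_{L,S})\big),
\end{equation}
where $\mathcal E_{L,S}=\{\|H^{L,S}\|\le K,\ |\bm_k(H^{L,S},e)-x|\le3\eta\}$.

\subsection{Proof of Proposition \ref{upper}}

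Fix $K,\delta,K_1$ as in \eqref{good}, and then a small $\gamma>0$. Take $r$ from Lemma \ref{rank}, applied to blocks of admissible matrices. For each integer $\ell$ we choose a small $\varepsilon(\ell)>0$. The conditions on it appear below, and involve only $\ell$, the constants already fixed and the sequence of vectors $e$. The constants $C$ do not depend on $\gamma,r,\ell$ or $N$.

\medskip\noindent\emph{Step 1: choice of $L$ and $S$.}
Starting from $\ell_0$, define $\varepsilon_n=\varepsilon(\ell_n)$ and choose $\ell_{n+1}$ much larger than $\ell_n+1/\varepsilon_n$. Given $w$, list first the indices $1,\dots,\ell_0$ and then the others by decreasing $\rho_i$. Let $L_n$ consist of the first $\ell_n$ indices and $S_n$ of the first $\lfloor\varepsilon_nN\rfloor$. For large $N$, we have $N\rho_j^2\le C/\varepsilon_n$ when $j\notin S_n$, and $\rho_i^2\le C/(\ell_{n+1}-\ell_0)$ when $i\notin L_{n+1}$. Therefore
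\[\Delta(w;L_n,S_n)\le C\sum_{i\notin L_n}\rho_i^2\min\Big(1,\frac{\rho_i}{\sqrt{\varepsilon_n}}\Big)
\le C\sum_{i\in L_{n+1}\setminus L_n}\rho_i^2+\frac C{\sqrt{\varepsilon_n(\ell_{n+1}-\ell_0)}}.\]
We choose $\ell_{n+1}$ so that the last term is at most $\gamma/(2C_1)$. The sets $L_{n+1}\setminus L_n$ are disjoint. So there is $n_*$, independent of $w$ and $N$, such that $C_1\Delta(w;L_n,S_n)\le\gamma$ for some $n<n_*$.

Thus \eqref{transfer} holds for the family of pairs $\{1,\dots,\ell_0\}\subset L\subset S$ with $|L|=\ell_n$ and $|S|=\lfloor\varepsilon_nN\rfloor$, $n<n_*$. If the $\varepsilon(\ell)$ are small, this family has at most $e^{\gamma N}$ members. Fix one, and write $\ell=|L|$, $\varepsilon=\varepsilon(\ell)$, $M=S\setminus L$ and $H=H^{L,S}$.

\medskip\noindent\emph{Step 2: covering.}
Take a $\gamma$-net of the Hermitian $S\times S$ matrices of rank at most $r$ and norm at most $K$. For small $\varepsilon$ it has at most $e^{\gamma N}$ elements. By Lemma \ref{rank}, on $\mathcal E_{L,S}$ and outside an event of probability $e^{-RN}$, the block $H_S$ is within $2\gamma$ of an element $P$ of the net. Let $H^P$ be $H$ with this block replaced by $P$. By independence,
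\begin{equation}\label{cover}
\P(\mathcal E_{L,S})\le e^{-RN}+\sum_P\pi_1(P)\pi_2(P),
\end{equation}
where
\[\pi_1=\P(\|H_S-P\|\le2\gamma),\qquad \pi_2=\P\big(\|H^P\|\le K+2,\ |\bm_k(H^P,e)-x|\le3\eta+C\gamma\big).\]
We shall show that $\pi_1\pi_2\le e^{-(R-2\gamma)N}$. We may assume that both factors exceed $e^{-RN}$.

\medskip\noindent\emph{Step 3: the block.}
The Hermitian matrices within $2\gamma$ of $P$, with zero diagonal on $M$, form a compact convex set. By Chernoff's bound and the minimax theorem, this set contains a matrix $\tilde A$ with
\[-\log\pi_1\ge\sum_{i\in L}\Lambda_\circ^*(\sqrt N\tilde A_{ii})+\sum_{i<j}\Lambda^*(\sqrt N\tilde A_{ij}).\]
Taking Legendre transforms in \eqref{tail} gives
\[\frac1N\Lambda^*(\sqrt N\tilde a)\ge\min_a\Big\{\psi^*(a)+\frac{|a-\tilde a|^2}{4\gamma}\Big\}-\frac{C_\gamma}N,\]
and similarly on the diagonal. Replace each entry of $\tilde A$ having an index in $L$ by the corresponding minimizer, and call the resulting Hermitian matrix $A$. There are at most $\ell\varepsilon N$ such entries on or above the diagonal, and we require $C_\gamma\ell\varepsilon\le\gamma$. Then
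\[\cA(A,\sqrt N)+\frac{\|A-\tilde A\|_\HS^2}{8\gamma}\le-\frac1N\log\pi_1+\gamma\le R+1.\]
Consequently
\begin{equation}\label{pi1}
\|A-P\|\le C\sqrt\gamma,\qquad\pi_1\le\exp\big(-N(\cA(A,\sqrt N)-\gamma)\big).
\end{equation}

\noindent\emph{Step 4: the other entries.}
Split $M=M_0\sqcup M_1$ with $|M_0|=r$. The projection of the range of $P$ on $\F^M$ has dimension at most $r$. So there is a unitary map $O$ of $\F^M$ such that $O^*PO$ is supported on $S_0\times S_0$, where $S_0=L\cup M_0$. Call this corner $P_0$. The entries indexed by $M\times S^c$ are Gaussian, so conjugation by $O$ preserves the law of the entries outside $S\times S$.

Fill the zero entries in $(S\times S)\setminus(S_0\times S_0)$ with new independent variables: copies of $X/\sqrt N$ on $M_1\times L$, and entries of a Gaussian matrix elsewhere. By \eqref{norm}, for small $\varepsilon$ the added matrix has norm at most $\gamma$ with probability at least $1/2$. Replace $O^*e$ by the vector obtained from $e$ by deleting the coordinates in $S_0\setminus\{1,\dots,\ell_0\}$. By uniform integrability, this moves the vector by at most $\gamma$ for small $\varepsilon$.

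We now have a bordered matrix as in Lemma \ref{lanczos}, with corner $P_0$. Its Gram matrix $\Gamma_N$ is that of Lemma \ref{gram}, for $L\sqcup M_0$ and $D_N=S_0^c$, and is independent of $\cJ_N$. Hence
\[\pi_2\le2\,\P\big(\|\Gamma_N\|+\|\cJ_N\|\le C,\ |\Phi(P_0,\Gamma_N,\cJ_N)-x|\le3\eta+C\gamma\big).\]
The size $\ell+r$ of $P_0$ takes finitely many values. Moving $P_0$ to a finite $\gamma$-net leaves finitely many compact sets to consider. Lemmas \ref{lanczos} and \ref{gram} apply to them, uniformly in $S_0$ since they hold for any sequence $D_N$. For large $N$ we thus find $\Gamma$ and $\cJ$, of norms at most $C$, with
\begin{equation}\label{pi2}
|\Phi(P_0,\Gamma,\cJ)-x|\le3\eta+C\gamma,\qquad\pi_2\le\exp\big(-N(\cH(\Gamma)+\cI(\cJ)-\gamma)\big).
\end{equation}
These costs are finite, so $\Gamma_{00}=1$ and the $\ba_j$ are invertible. A small convex combination with the identity makes $\Gamma$ invertible and does not increase $\cH$.

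\medskip\noindent\emph{Step 5: conclusion.}
Adjoin the indices of $M_1$ to $(P_0,\Gamma,\cJ)$ and conjugate back by $O$. By (P1) and (P2), this gives a triple on $S$ with corner $P$ and the same $\Phi$ and $\cI$, and $\cH$ does not increase. Replace $P$ by $A$ and take $t=\sqrt N$. We obtain a configuration $\omega$. By (P3),
\[|\bm_k(\nu_\omega)-x|\le3\eta+C\sqrt\gamma\le4\eta\]
for small $\gamma$. So $\cC(\omega)\ge R$, and \eqref{pi1} and \eqref{pi2} give $\pi_1\pi_2\le e^{-(R-2\gamma)N}$. By \eqref{transfer} and \eqref{cover}, the upper limit in the proposition is at most $-R+5\gamma$. Let $\gamma\to0$. \qed

\subsection{Proof of Proposition \ref{lower}}

Assume $\cC(\omega)<\infty$. Since $\eta$ is arbitrary, (P3) allows two small modifications of $\omega$. By Lemma \ref{gram}, we may suppose that $\Gamma=\Gamma(f)$ and prove the bound with
\[\cC=\cA(A,t)+{\rm Ent}(f)+\cI(\cJ)\]
in place of $\cC(\omega)$. We may also multiply the $M\times M$ block of $A$ by a factor slightly below $1$, which does not increase the cost. For distinct $i,j\in M$, the point $tA_{ij}$ is then interior to the domain of $\Lambda^*$, so $tA_{ij}=\nabla\Lambda(\theta_{ij})$ for some $\theta_{ij}$.

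Identify $L$ with $\{1,\dots,|L|\}$. For each $i\in M$ choose a group of $n=\lfloor\sqrt N/t\rfloor$ indices, the groups being disjoint from each other and from $L$. Let $S_N$ be the union of $L$ and the groups, and let $D$ be its complement. Let $U:\F^S\to\F^{S_N}$ be the isometry which fixes $\F^L$ and sends the basis vector $i\in M$ to the normalized indicator of its group. The hybrid $H=H_N^{L,S_N}$ is built from four independent parts:
\[H_{S_N},\qquad B=H_{D\times S_N}U,\qquad B'=H_{D\times S_N}(1-UU^*),\qquad G=H_D.\]
Put $v=(\xi_a/\sqrt N)_{a\in D}$ and $(v,B)=F\Gamma_N^{1/2}$.

\medskip\noindent\emph{Step 1: a change of measure.}
Let $\gamma_N\to0$ slowly. Define a law $\Q$ as follows, leaving $B'$ and the noise unchanged.
\begin{itemize}
\item Tilt by $e^{\theta_{ij}\cdot X}$ the entries joining the groups of $i\ne j\in M$. These $n^2$ entries contribute $Nt^{-2}\Lambda^*(tA_{ij})+o(N)$ to $\log d\Q/d\P$, in $\Q$-probability.
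\item For $i\in L$ and $a$ in the group of $j$, condition on $|\sqrt nH_{ia}-A_{ij}|\le\gamma_N$. By the LDP for $X/s$ with $s^2=N/n$, these $n$ entries contribute at most $N\psi^*(A_{ij})+o(N)$. For $i,j\in L$, condition in the same way on $|H_{ij}-A_{ij}|\le\gamma_N$.
\item Tilt the rows of $\sqrt NB$ by the kernel $f$.
\item Given $B$, condition $G$ on the event that the blocks of $\cJ_N$ of index $j<k$ are within $\gamma_N$ of those of $\cJ$.
\end{itemize}
By Lemmas \ref{lanczos} and \ref{gram}, $N^{-1}\log d\Q/d\P\le\cC+o(1)$ in $\Q$-probability. So events whose $\Q$-probability tends to $1$ have $\P$-probability at least $e^{-N(\cC+o(1))}$. All limits below are in $\Q$-probability.

We have $\|H_{S_N}-UAU^*\|\to0$. For the entries with an index in $L$, this holds in Hilbert--Schmidt norm. On the groups, the mean is $tn/\sqrt N$ times the required block, and the fourth power of the centered block has expected trace $O(n^3/N^2)=o(1)$. Also $\Gamma_N\to\Gamma$. By Lemma \ref{lanczos} and \eqref{norm}, $\|H\|$ is bounded by a constant with probability tending to $1$. We take $K$ well above this constant in \eqref{good}, with $R=\cC+1$.

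\medskip\noindent\emph{Step 2: the trajectory.}
Let
\[H'=\begin{pmatrix}UAU^*&UB^*\\BU^*&G\end{pmatrix},\qquad e'=\alpha\oplus\alpha_0v,\]
and let $w'$ be the trajectory of $(H',e')$ driven by the restrictions of the $\zeta_j$ to $D$. The vectors $w'_j$ lie in ${\rm Range}(U)\oplus\F^D$ and are independent of $B'$. Given $w'_j$, the mean of $|B'^*w'_{j,D}|^2$ is at most $|S_N||w'_j|^2/N$. Therefore $(H-H')w_j'\to0$. Since $e-e'$ and the restrictions of the $\zeta_j$ to $S_N$ also tend to $0$, induction gives $|w-w'|\to0$. By Lemma \ref{lanczos}, $\bm_k(H',e')\to\bm_k(\nu_\omega)$. So $|\bm(w)-\bm_k(\nu_\omega)|\le2\eta$ with probability tending to $1$.

\medskip\noindent\emph{Step 3: delocalization.}
Call a sequence of random vectors of $\F^D$ \emph{spread} if, for every $\varepsilon_N\to0$, the largest norm of a restriction to at most $\varepsilon_NN$ coordinates tends to $0$. The vector $v$ is spread by uniform integrability. The columns of $B$ are spread because $\sqrt NB$ has entries with bounded fourth moments. Since $\Gamma$ is invertible, the columns of $F$ are spread too.

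Given $B$, the joint law of $G$ and the noise on $D$ is invariant under the unitary maps fixing the columns of $F$. So the component of $w'_{j,D}$ orthogonal to $F$ has a uniformly distributed direction. A uniform unit vector of $F^\perp$ is within $o(1)$ of a normalized Gaussian vector, hence is spread. It follows that each $w_{j,D}$ is spread. On the groups, the coordinates of $w_j'$ are $O(n^{-1/2})$. Thus $\max_{i\notin L}\rho_i\to0$. For any $u_N$,
\[\Delta(w;L,S_N)\le C(1+u_N)\max_{i\notin L}\rho_i+C\sum_{j\in D:\,\sqrt N\rho_j>u_N}\rho_j^2 .\]
The last sum has at most $CN/u_N^2$ terms. Letting $u_N\to\infty$ slowly, we obtain $\Delta(w;L,S_N)\to0$.

\medskip\noindent\emph{Step 4: conclusion.}
For some $\gamma_N'\to0$, the set
\[\{w:\ |w|\le K_1,\ \Delta(w;L,S_N)\le\gamma_N',\ |\bm(w)-\bm_k(\nu_\omega)|\le2\eta\}\]
has $\Q$-probability tending to $1$. It thus contains the trajectory of the hybrid with probability at least $e^{-N(\cC+o(1))}$. By Lemma \ref{comp}, the same holds for the trajectory of $H_N$. The exceptional event in \eqref{good} has probability at most $e^{-(\cC+1)N}$, and the proposition follows. \qed

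\section{Large deviations near the semicircle distribution}

\subsection{Main results}

The first result requires neither regular tails, nor identically distributed entries, nor a profile.

\begin{theorem}\label{near}
There are $\kappa,c_0>0$, depending only on $\sigma$, with the following property. Let $H_N$ be admissible, with $\sqrt NH_{ij}$ standard for $i\neq j$, and suppose $\|e\|_\infty=o(N^{-1/4})$. Then $(\muN)$ satisfies in $\Mmd$, with speed $N$, the large deviation lower bound with rate $\IKS$ and the upper bound with rate
\[\underline I=\max\{\kappa\IKS,\ \min(\IKS,c_0)\}.\]
\end{theorem}

A flat vector satisfies the assumption after a change of norm $o(1)$. So for flat vectors the rate function of Theorem \ref{main} satisfies $\underline I\le I\le\IKS$. It equals $\IKS$ on $\{\IKS\le c_0\}$. It is finite exactly on the Killip--Simon class, where the Jacobi coefficients satisfy $\sum b_j^2+\sum(a_j-1)^2<\infty$.

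\begin{remark}
The exponent $1/4$ is optimal for every real, non-Gaussian, sub-Gaussian law $X$. Let $e$ be the normalized indicator of $\lfloor\sqrt N\rfloor$ coordinates. The diagonal contribution to $\langle e,H_Ne\rangle$ is negligible at speed $N$. By Cram\'er's theorem this first moment has rate $\Lambda^*(x)/2$. The conclusion of Theorem \ref{near} would force this rate to be $x^2/4$ near $0$, so $X$ would be Gaussian.
\end{remark}

\begin{theorem}\label{crit}
In Theorem \ref{main}, suppose that $e$ is flat. Then $I=\IKS$ on the whole of $\Mmd$ if and only if
\begin{equation}\label{sharp}
\Lambda(\theta)\le\frac{|\theta|^2}{2\beta}\quad(\theta\in\F)\qquad\text{and}\qquad\psi_\circ(\theta)\le\frac{\theta^2}\beta\quad(\theta\in\R).
\end{equation}
\end{theorem}

\subsection{Two consequences of the sum rule}

Consider a triple with $\Gamma_{00}=1$, and let $\nu$ be the spectral measure of $(T,v_0)$. Write
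\[\Gamma=\begin{pmatrix}1&z^*\\z&q+zz^*\end{pmatrix},\qquad
g_+(x)=g(\max(x,1)),\quad g_-=g-g_+,\quad\chi(x)=\min(|x|,x^2),\]
and set $\cN(A,\Gamma)=\Tr A^2+|z|^2+\Tr\chi(q-1)$.

\begin{lemma}\label{det}
\begin{enumerate}
\item $\IKS(\nu)\le\beta'\big[\frac12\Tr A^2+|z|^2+\Tr g_+(q)\big]+\cI(\cJ)$.
\item For each $\kappa\in(0,1]$ there is $c_0>0$, independent of $S$, such that $\kappa\cN(A,\Gamma)+\cI(\cJ)\ge\underline I(\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\IKS$ is lower semicontinuous, we may assume that $\Gamma$ is invertible. Let $\bff$ be the canonical basis of $\F^S$, viewed as an isometry, and let $e=v_0$. Then
\begin{equation}\label{Azq}
A=\bff^*T\bff,\qquad z=\bff^*Te,\qquad q=\bff^*T^2\bff-A^2-zz^*.
\end{equation}
Thus $q$ is the Gram matrix of the projection of $T\bff$ on $(\bff,e)^\perp$. We compute $\cS(T,(\bff,e))$ in two ways.

In the Gram--Schmidt basis generated by $(\bff,e)$, the first $|S|$ terms of \eqref{band} add up to
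\[c_G=\beta'\big[\tfrac12\Tr A^2+|z|^2+\Tr g(q)\big],\]
because $\prod_{i\le|S|}T_{i,i+p}^2=\det q$. The remaining basis vectors form a Gram--Schmidt basis for $\cJ$ and its first block. So the family is cyclic, and $\cS(T,(\bff,e))=c_G+\cI(\cJ)<\infty$.

Next, split $T=J\oplus T'$, where $J$ is the restriction to the cyclic subspace of $e$. Write accordingly $\bff=u\oplus\bff'$, and put $\Omega=(1-u^*u)^{1/2}$. The matrix spectral measure of $(u,e)$ has a density of rank one with respect to $\nu$. So $\det h$ is the density of $\nu$ times the determinant of the density for $\bff'$. In particular $\Omega$ is invertible, and $\bff''=\bff'\Omega^{-1}$ is a cyclic orthonormal family for $T'$. The outliers of $T$ are those of $J$ and $T'$. We obtain
\begin{equation}\label{ident}
c_G+\cI(\cJ)=\IKS(\nu)+\cD,\qquad\cD=-\beta'\log\det\Omega^2+\cS(T',\bff'').
\end{equation}

1. Let $\ba$ be the first subdiagonal block of $(T',\bff'')$, and let $q_1=\ba^*\ba$. The second block of this representation is orthogonal to $(\bff,e)$, so $q\ge\Omega q_1\Omega$. For $\Theta\ge0$ we have $1+\Omega\Theta\Omega\ge\Omega(1+\Theta)\Omega$. Hence
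\begin{align*}
\log\det(1+\Theta)-\Tr\Theta q&\le-\log\det\Omega^2+\log\det(1+\Omega\Theta\Omega)-\Tr\Omega\Theta\Omega q_1\\
&\le-\log\det\Omega^2+\Tr g(q_1)\le\cD/\beta' .
\end{align*}
The supremum of the left side over $\Theta\ge0$ is $\Tr g_-(q)$. So $\beta'\Tr g_-(q)\le\cD$, and \eqref{ident} gives point 1.

2. Since $g_+(x)\le\chi(x-1)$, point 1 gives $\kappa\IKS(\nu)\le\kappa\cN+\cI(\cJ)$. It remains to show that $\IKS(\nu)\le\kappa\cN+\cI(\cJ)$ when the right side is at most $c_0$. By \eqref{ident}, this amounts to
\begin{equation}\label{goal}
c_G-\cD\le\kappa\cN .
\end{equation}
We may assume $\cD\le c_G$. Below, $C$ depends only on $\kappa$. For small $c_0$ we have $\|q-1\|\le1/4$. Then $\cN$ is the squared Euclidean norm of $(A,z,q-1)$, and $c_G\le C\cN$. Therefore
\[\|u\|_\HS^2\le-\log\det\Omega^2\le\cD/\beta'\le C\cN .\]
Identify $J$ with the Jacobi matrix of $\nu$, and let $J_0$ be the free Jacobi matrix. As $\IKS(\nu)\le c_0/\kappa$, the scalar sum rule gives $\|J-J_0\|\le C\sqrt{c_0}$.

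Now put $T_0=J_0\oplus T'$ and keep the vectors $(\bff,e)$, which remain cyclic. The splitting above gives $\cS(T_0,(\bff,e))=\cD$. Define $A^0,z^0,q^0$ by \eqref{Azq} with $T_0$ in place of $T$, and let $c_G^0$ be the corresponding value of $c_G$. Keeping only the first $|S|$ terms of \eqref{band} yields $c_G^0\le\cD$. Moreover
\[A-A^0=u^*(J-J_0)u,\quad z-z^0=u^*(J-J_0)e,\quad\bff^*(T^2-T_0^2)\bff=u^*(J^2-J_0^2)u.\]
So the Euclidean distance between $(A,z,q)$ and $(A^0,z^0,q^0)$ is at most $C\sqrt{c_0\cN}$. On the segment joining them, the gradient $\beta'(A,2z,1-q^{-1})$ of $c_G$ has norm at most $C\sqrt\cN$. Hence $c_G-\cD\le c_G-c_G^0\le C\sqrt{c_0}\,\cN$, which gives \eqref{goal} for small $c_0$.
\end{proof}

\subsection{Proof of Theorem \ref{near}}

\emph{Lower bound.} Let $\IKS(\nu)<\infty$. Let $\cJ$ be the Jacobi matrix of $\nu$, made free from index $k$ on. Follow the proof of Proposition \ref{lower} with $L=S=\emptyset$ and $F=e$. The hybrid is a Gaussian matrix, and only the conditioning of $G$ is needed. Under $\Q$, each $w_j$ is a bounded multiple of $e$ plus a bounded vector with uniform direction in $e^\perp$. So $\max_i\rho_i=o(N^{-1/4})$, and
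\[\Delta(w;\emptyset,\emptyset)\le C\sqrt N\max_i\rho_i^2\to0.\]
Step 4 of that proof gives the lower bound with $\cI(\cJ)\le\IKS(\nu)$.

\medskip\noindent\emph{Upper bound.} Fix $k,x,\eta,R$. Choose $s=s_N$ with $s/\sqrt N\to\infty$ and $s\|e\|_\infty^2\to0$. In particular $s=o(N)$. If $S$ consists of the $s$ indices with largest $\rho_i$, then $\Delta(w;S,S)\le C\sqrt N/s\to0$. There are $e^{o(N)}$ sets of size $s$. By \eqref{transfer}, it suffices to bound $\P(\mathcal E_{S,S})$ uniformly in $S$.

The hybrid $H^{S,S}$ is a bordered matrix with independent parts $A,B,G$. Up to $o(1)$, the vector $e$ equals its normalized restriction $v$ to $S^c$. Let $\Gamma$ and $\cJ_N$ be given by Lemma \ref{lanczos}. By sub-Gaussianity, \eqref{HW} and the Cauchy--Schwarz inequality, each of the $2k+2$ matrices
\[A,\qquad\Gamma-\E\Gamma,\qquad\bb_j,\qquad\ba_j^2-\E\ba_j^2\qquad(j<k)\]
satisfies the assumption of Lemma \ref{rank}, with constants depending only on $\sigma$. Their norms are bounded on $\mathcal E_{S,S}$, and $\E\Gamma$, $\E\ba_j^2$ are within $o(1)$ of the identity.

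Fix $\gamma>0$. Outside an event of probability $Ce^{-RN}$, each of these matrices has fewer than $r$ eigenvalues of modulus above $\gamma$. The corresponding eigenvectors lie in $\F\oplus\mathcal V$, for a subspace $\mathcal V\subset\F^S$ of dimension $(2k+2)r$. Move the projection on $\mathcal V$ to a $\gamma$-net of projections, which has $e^{o(N)}$ elements. Each matrix is then within $C\gamma$ of its compression. Let $(A',\Gamma',\cJ')$ be the triple obtained by compressing $A$ to $\mathcal V$ and $\Gamma,\bb_j,\ba_j^2$ to $\F\oplus\mathcal V$. By (P1)--(P3), for small $\gamma$ and large $N$,
\begin{equation}\label{compr}
|\Phi(A',\Gamma',\cJ')-x|\le3\eta+C\sqrt\gamma\le4\eta .
\end{equation}

For a fixed $\mathcal V$ in the net, $A',\Gamma',\cJ'$ are independent and of fixed dimension. The compressed blocks are again Gaussian and Wishart matrices, the latter with $N-o(N)$ degrees of freedom. So $\cJ'$ has rate $\cI$. Chernoff's bound gives $A'$ an upper bound with rate $c\Tr A'^2$. For $\Gamma'$, linear test functions of $z$ give a rate at least $c|z|^2$. By \eqref{HW}, the rate is also at least
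\[\sup_{\|\Theta\|\le c}\big\{\Tr\Theta(q+zz^*-1)-C\|\Theta\|_\HS^2\big\}\ge c'\Tr\chi(q-1)-c|z|^2 .\]
A convex combination of these two bounds shows that the triple satisfies the upper bound on compact sets with rate $\kappa\cN+\cI$. This holds uniformly in $S$ and $\mathcal V$, with $\kappa\in(0,1]$ depending only on $\sigma$. By \eqref{compr} and Lemma \ref{det},
\[\limsup_N\frac1N\log\P\big(|\bm_k(H_N,e)-x|\le\eta\big)\le-\min\Big(R,\ \inf\{\underline I(\nu):|\bm_k(\nu)-x|\le4\eta\}\Big).\]
Let $R\to\infty$. Lower semicontinuity of $\underline I$ and exponential tightness complete the proof. \qed

\subsection{Proof of Theorem \ref{crit}}

Assume \eqref{sharp}. Taking Legendre transforms gives $\cA(A,t)\ge\beta'\Tr A^2/2$. Let $q_+=\max(q,1)$, and define $\Theta$ by
\[Z\Theta Z^*=\beta'\big(|Y|^2-(Y-\xi z^*)q_+^{-1}(Y-\xi z^*)^*\big).\]
This is a convex quadratic function of $Y$. Its exponential is therefore a Gaussian mixture of exponentials of affine functions. By \eqref{sharp}, $\lambda(\Theta,x)$ is at most its value for Gaussian $Y$, which is $\beta'\log\det q_+$. Hence
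\[\cH(\Gamma)\ge\beta'\big[|z|^2+\Tr(q-q_+^{-1}q-\log q_+)\big]=\beta'\big[|z|^2+\Tr g_+(q)\big].\]
Lemma \ref{det} gives $\cC(\omega)\ge\IKS(\nu_\omega)$ for all $\omega$, so $I\ge\IKS$. We have already seen that $I\le\IKS$.

Suppose now that \eqref{sharp} fails. There are two cases.
\begin{itemize}
\item If $\Lambda^*(x)<\beta'|x|^2$ for some $x$, take $L=\emptyset$, $M=\{1,2\}$, $A_{12}=bx/|x|$ and $t=|x|/b$.
\item If $\psi_\circ^*(x)<\beta'/2$ for some $x=\pm1$, take $L=\{1\}$, $M=\emptyset$ and $A=bx$.
\end{itemize}
In both cases $\cA(A,t)=c\Tr A^2$ for all $b>0$, with $c<\beta'/2$.

Take $\cJ$ free and $\Gamma=\Gamma(f)$, where $f(x,y)=1+\varepsilon\varphi_1(x)\cdot\varphi_2(y_1)$. Here $\varphi_1,\varphi_2$ are bounded continuous truncations of the identity at a high level, $\varphi_2(Y_1)$ is recentered, and $\varepsilon$ is small. Then $\Gamma$ is invertible and $\cH(\Gamma)<\infty$. Since $\E(\xi\cdot Y_1)^2>0$, the vector $z$ is a nonzero multiple of the first basis vector. So $z^*y\ne0$ for each unit eigenvector $y$ of $A/b$.

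As $b\to\infty$, each eigenvalue of $A$ gives an eigenvalue $E=\pm b+O(1)$ of $T$, with eigenvector $y_b\oplus(E-\cJ)^{-1}v_Sy_b$ and $y_b\to y$. Its scalar product with $v_0$ is $E^{-1}(z^*y+o(1))\ne0$, so $E$ is an atom of $\nu_\omega$. Since $\mathcal F(E)\sim E^2/2$, for large $b$
\[\IKS(\nu_\omega)\ge(\beta'/2-o(1))\Tr A^2>c\Tr A^2+\cH(\Gamma)\ge I(\nu_\omega).\]
This proves the theorem. \qed

\subsection{Some distributions}

Every bounded law has regular sub-Gaussian tails, with $\psi=0$. The Rademacher and uniform laws satisfy \eqref{sharp}. A centered and normalized Bernoulli law of parameter different from $1/2$ does not, because its third moment is nonzero. For centered Erd\H os--R\'enyi matrices of such a density and the constant vector, the LDP therefore holds with a rate function which agrees with $\IKS$ below the level $c_0$ and is strictly smaller at some measures. The same is true of the diluted Gaussian law $(1-p)\delta_0+p\,\mathcal N(0,1/p)$ with $0<p<1$, for which $\psi(\theta)=\theta^2/(2p)$.

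\end{document}
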